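\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\g}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rr}{\mathfrak r}
\newcommand{\Dir}{\mathsf D}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}

\title{A contact sphere theorem for arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove both the compatibility and the pinching hypotheses from the contact sphere theorem of Etnyre, Komendarczyk and Massot. Given any Riemannian metric on a closed contact 3--manifold, if the sectional curvature exceeds an explicit function measuring the failure of compatibility, then the universal cover is the standard contact sphere. The function vanishes for compatible metrics. We also give versions involving only the Ricci curvature, and overtwisted examples that limit further improvement. The proofs use spectral flow and the Seiberg--Witten equations.
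\end{abstract}

\maketitle

\section{Introduction}

Curvature can force a contact structure on a 3--manifold to be tight. Call a metric $g$ \emph{compatible} with $\xi$ if the unit contact form satisfies $*d\alpha=\theta'\alpha$ for a positive constant $\theta'$. The contact sphere theorem of Etnyre, Komendarczyk and Massot \cite{EKM} says that a closed contact 3--manifold with a compatible metric of $4/9$-pinched sectional curvature is covered by $(S^3,\xi_{\rm std})$. Ge and Huang \cite{GH} lowered the constant to $1/4$.

Compatibility is a rigid condition, and it cannot simply be dropped. Peralta-Salas and Slobodeanu \cite{PS} found overtwisted structures for which the round metric is \emph{weakly compatible}, meaning that some Reeb field is orthogonal to $\xi$. In \cite[Section 6.2]{EKM} it is proposed that a sphere theorem should hold for weakly compatible metrics, once the curvature hypothesis is corrected by terms measuring the failure of compatibility. We prove such a theorem for all metrics, with no upper curvature bound.

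Let $g$ be any metric on $(M,\xi)$, oriented by $\xi$, and let $n$ be a local unit normal to $\xi$. As in \cite{EKM}, consider the rotation speed and the vector field
\[
\theta'=\g{\operatorname{curl}n,n}>0,\qquad D_g=\nabla_nn-(\dv n)\,n .
\]
Neither depends on the sign of $n$. For a weakly compatible metric whose Reeb field has length $\rho$ one has $D_g=(\nabla\ln\theta')^\perp-\nabla\ln\rho$, and for a compatible one $D_g=0$. We write $f^+=\max(f,0)$.

\begin{theorem}[Contact sphere theorem]\label{main}
Let $(M,\xi)$ be a closed connected contact 3--manifold and $g$ any Riemannian metric on $M$. If at every point
\[
\sec(g)>\theta'|D_g|+\tfrac12|D_g|^2+\tfrac12(\dv D_g)^+,
\]
then the universal cover of $(M,\xi)$ is contactomorphic to $(S^3,\xi_{\rm std})$.
\end{theorem}

This is a positive curvature counterpart of the theorem in \cite{EKM} that a complete weakly compatible metric with $\sec\le-\sup|D_g|^2$ forces universal tightness. By Equation~\eqref{div} below, the hypothesis involves only the curvature and one derivative of $\xi$. So it persists under $C^2$-small changes of $g$ and $C^1$-small changes of $\xi$.

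Theorem~\ref{main} follows from a statement about Ricci curvature. At each point let $X=\Ric(n,n)$, let $w$ be the component of the vector $\Ric(n)$ in $\xi$, and let $m$ be the least Ricci curvature of a unit vector in $\xi$. Define
\[
\rr=\text{the smaller eigenvalue of }\begin{pmatrix}X&|w|\\|w|&m\end{pmatrix}.
\]
We will see that $2\min\sec\le\rr\le\min\Ric$.

\begin{theorem}\label{general}
The conclusion of Theorem~\ref{main} holds if at every point
\begin{equation}\label{hyp}
\rr>2\theta'|D_g|+|D_g|^2+(\dv D_g)^+ .
\end{equation}
\end{theorem}

The correction vanishes exactly when $n$ is geodesic and divergence free, and then $\theta'$ may still vary. On the round sphere such vector fields were classified by Gluck and Gu \cite{GG}.

\begin{corollary}\label{cor}
Let $n$ be a unit, geodesic, divergence free vector field on a closed connected 3--manifold. Suppose that the sectional curvature is positive, or that the Ricci curvature is positive and pointwise strictly $1/4$-pinched. Then $n^\perp$ is a contact structure covered by $(S^3,\xi_{\rm std})$.
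\end{corollary}

For compatible metrics the proof has a free parameter, which gives more.

\begin{theorem}\label{ricci}
Let $g$ be compatible with the closed connected contact 3--manifold $(M,\xi)$. The conclusion of Theorem~\ref{main} holds if $\Ric\ge\theta'^2/10$. It also holds if $\frac1{18}K\le\Ric\le K$ for a constant $K>0$.
\end{theorem}

For comparison, the round sphere has $\Ric=\theta'^2/2$. We do not settle whether $\Ric>0$ alone suffices for compatible metrics, a possibility raised in \cite{EKM}. However, our condition $|w|^2<Xm$ has the best possible constant, and positivity cannot be replaced by almost nonnegativity.

\begin{proposition}\label{sharp}
For every $C>1$ there is an overtwisted contact structure on $S^3$ with a compatible metric such that $X>0$, $m>0$ and $|w|^2<CXm$. In particular the scalar curvature $S$ is positive and $\Ric\ge\rr\ge-(\sqrt C-1)S$.
\end{proposition}

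The proofs in \cite{EKM,GH} cover the manifold by two balls. Ours has two other steps. First, a spectral flow argument shows that $\xi$ is homotopic to $\xi_{\rm std}$ as a plane field. Second, we glue a 4--ball to a symplectic cap and show that the Seiberg--Witten equations have exactly one solution, which is impossible for a suitable cap of an overtwisted structure. The second step builds on Taubes' uniqueness argument \cite{Taubes} and its extension to contact boundaries by Kronheimer and Mrowka \cite{KM}. Lisca \cite{Lisca} combined the latter with positive scalar curvature, and Cheng and Chiu \cite{CC} studied monopoles under pseudohermitian curvature conditions.

\medskip
\noindent\emph{Outline:} Section~\ref{S:conn} computes the curvature of some connections attached to a plane field. Section~\ref{S:hom} determines the homotopy class of $\xi$. Section~\ref{S:dirac} constructs a Dirac operator adapted to $\xi$, and Section~\ref{S:SW} uses it to prove tightness. Section~\ref{S:CST} assembles the sphere theorems, and Section~\ref{S:ex} proves Proposition~\ref{sharp}.

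\section{Plane fields and metric connections}\label{S:conn}

We assume that $n$ is globally defined and abbreviate $D_g$ to $D$. Let $\pi$ and $\pi_n$ be the orthogonal projections to $\xi$ and $\R n$, and let $J=n\times\cdot$. The notation $n\otimes z$ means the endomorphism $\g{z,\cdot}n$, and $e_1,e_2,e_3$ is a local oriented orthonormal frame.

\subsection{Curvature}
Put $P=\frac S2-\Ric$. The curvature tensor is $R(u,v)z=-P(u\times v)\times z$, and $\g{Pz,z}$ is the sectional curvature of $z^\perp$ for unit $z$.

\begin{lemma}\label{alg}
We have $2\min\sec\le\rr\le\min\Ric$. If the eigenvalues of $\Ric$ at a point lie in $[\mu,4\mu)$ with $\mu>0$, then $\rr>0$ there.
\end{lemma}

\begin{proof}
The upper bound is clear. Subtracting $k$ from $P$ subtracts $2k$ from $\Ric$ and from $\rr$, so for the lower bound we may assume $P\ge0$ and prove $\rr\ge0$. Now $m\ge\g{Pn,n}$ and $X=\tr(\pi P)$. Since $w=-\pi Pn$, Cauchy--Schwarz gives $|w|^2\le mX$.

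If $\mu\le\Ric\le K$, evaluating $(\Ric-\mu)(K-\Ric)\ge0$ on $n$ gives
\begin{equation}\label{w}
|w|^2\le(X-\mu)(K-X).
\end{equation}
For $K<4\mu$ the right side is less than $\mu X\le mX$.
\end{proof}

\subsection{Connections}
An endomorphism $\Gamma$ of $TM$ defines a metric connection $\nabla^\Gamma_uz=\nabla_uz+\Gamma u\times z$. Its curvature is $-F_\Gamma(u\times v)\times\cdot$, where
\[
F_\Gamma=P-*d\Gamma-\cof\Gamma .
\]
Here $(*d\Gamma)(u\times v)=(\nabla_u\Gamma)v-(\nabla_v\Gamma)u$ and $(\cof\Gamma)(u\times v)=\Gamma u\times\Gamma v$. Set $D_\Gamma=\sum e_k\times\Gamma e_k$ and $\sigma_2(\Gamma)=\tr\cof\Gamma$. Then
\begin{equation}\label{traces}
\tr(*d\Gamma)=\dv D_\Gamma,\qquad |\Gamma|^2=(\tr\Gamma)^2+|D_\Gamma|^2-2\sigma_2(\Gamma).
\end{equation}

The choice $\Gamma_0=-J\nabla n$ makes $n$ parallel. It has $\tr\Gamma_0=\theta'$ and $D_{\Gamma_0}=D$. Define a vector field $j$ by $\nabla_un\times\nabla_vn=\g{j,u\times v}n$. Differentiating $\Gamma_0=-n\times\nabla n$ gives
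\begin{equation}\label{G0}
*d\Gamma_0=\pi P-2\,n\otimes j,\qquad\cof\Gamma_0=n\otimes j .
\end{equation}
Hence \eqref{traces} becomes
\begin{equation}\label{div}
\dv D=X-2\g{j,n},\qquad|\nabla n|^2=\theta'^2+|D|^2+\dv D-X .
\end{equation}

If $\nabla^\Gamma n=0$, then $F_\Gamma=n\otimes\Omega$ for a vector field $\Omega$. We call $\Gamma$ \emph{dominated} if $\nabla^\Gamma n=0$, $D_\Gamma=D$ and
\begin{equation}\label{dom}
|\Omega|+\dv D+\tfrac12|D|^2<\tfrac S2 .
\end{equation}
Write $\Omega_n=\g{\Omega,n}$. The trace of $F_\Gamma$ is $\Omega_n=\frac S2-\dv D-\sigma_2(\Gamma)$, so \eqref{dom} is equivalent to
\begin{equation}\label{dom2}
|\Omega|<\Omega_n+\sigma_2(\Gamma)-\tfrac12|D|^2 .
\end{equation}

\subsection{Dirac operators}
View $\mathbb S=\R\oplus TM$ as a bundle of quaternion algebras, with its real inner product. We write its sections as $\psi=a+y$, with $a=a_0+a_1n$ and $y\in\xi$. The vector $q=\psi n\bar\psi$ satisfies
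\[
\g{q,n}=|a|^2-|y|^2,\qquad|\pi q|=2|a||y| .
\]
Given $\Gamma$, put
\[
\tilde\nabla_u\psi=\nabla_u\psi-\tfrac12\psi\,\Gamma u,\qquad\Dir_\Gamma=\sum e_k\tilde\nabla_{e_k}.
\]
The complexification of $\Dir_\Gamma$ is the spin Dirac operator twisted by the $\mathrm{SU}(2)$ lift of $\nabla^\Gamma$. The Lichnerowicz formula reads
\[
\int|\Dir_\Gamma\psi|^2=\int|\tilde\nabla\psi|^2+W(\psi),\qquad W(\psi)=\tfrac S4|\psi|^2+\tfrac12\sum\g{e_k\psi\,F_\Gamma e_k,\psi}.
\]
A term $n\otimes z$ in $F_\Gamma$ contributes $-\frac12\g{z,q}$ to $W$. For $\Gamma=0$ the operator is $f+V\mapsto-\dv V+\nabla f+\operatorname{curl}V$, with kernel $H^0\oplus H^1$, and $W=\Ric(V,V)$.

For $p\in[\frac12,1]$ set $p'=1-p$ and $s=p-p'$. We use the family $\Gamma(p)=2p'\Gamma_0$. By \eqref{G0} its curvature is
\begin{equation}\label{Fp}
pP+p'(\pi_n-\pi)P+4pp'\,n\otimes j .
\end{equation}
Since $\pi_n-\pi$ is conjugation by $n$, the second term gives the Ricci curvature of the imaginary part of $\psi n$. Writing $\Ric[V]=\Ric(V,V)$, we get
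\begin{equation}\label{Wp}
W=p\Ric[y+a_1n]+p'\Ric[Jy-a_0n]-2pp'\g{j,q}.
\end{equation}

\section{The homotopy class of the contact structure}\label{S:hom}

From here to the end of Section~\ref{S:SW}, $M=S^3$ and $\Ric>0$. Call a continuous family $\Gamma(p)$, $p\in[\frac12,1]$, a \emph{good path} if
\begin{enumerate}
\item $\Gamma(1)=0$ and $\Gamma(\frac12)$ is dominated,
\item $\Dir_{\Gamma(p)}$ is invertible for $p<1$, and
\item the simple eigenvalue $0$ of $\Dir_{\Gamma(1)}$ becomes positive as $p$ leaves $1$.
\end{enumerate}

\subsection{Arbitrary metrics}

\begin{lemma}\label{path1}
If \eqref{hyp} holds, then $\Gamma(p)=2p'\Gamma_0$ is a good path.
\end{lemma}

\begin{proof}
Put $E=\theta'|D|$. As $X\ge\rr$, \eqref{hyp} and \eqref{div} give $|\nabla n|\le\theta'$. Hence $|\nabla_Dn|\le E$ and $|\pi j|\le|\nabla n||\nabla_nn|\le E$.

(1) For $\Gamma_0$ we have $\Omega=Pn+j$, so $|\pi\Omega|\le|w|+E$. Let $b=\sigma_2(\Gamma_0)-\frac12|D|^2$. By \eqref{div} and \eqref{hyp},
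\begin{align*}
2b&=X-\dv D-|D|^2>X-\rr+2E,\\
\Omega_n&=\tfrac12(S-X-\dv D)>m-\rr+2E .
\end{align*}
Since $|w|^2=(X-\rr)(m-\rr)$, Cauchy--Schwarz gives $2b\,\Omega_n>|\pi\Omega|^2$. This implies \eqref{dom2}.

(2) Let $p<1$ and $\Dir_{\Gamma(p)}\psi=0$. Put $A=(p^2a_1^2+p'^2a_0^2)^{1/2}$, so that $p'|a|\le A$. Substituting $2\g{j,n}=X-\dv D$ in \eqref{Wp} gives
\[
W\ge XA^2-2|w|A|y|+m|y|^2-4pEA|y|+pp'(\dv D)(|a|^2-|y|^2).
\]
We integrate the last term by parts. The connection $\nabla^{\Gamma_0}$ on $\mathbb S$ preserves the splitting $\psi=a+y$, and
\[
\nabla^{\Gamma_0}_D\psi=\tilde\nabla_D\psi+\tfrac12(\gamma\psi-s\psi\gamma),\qquad\gamma=\Gamma_0D\in\xi .
\]
The map $\psi\mapsto\gamma\psi-s\psi\gamma$ is skew, exchanges the two summands, and sends $a$ to a vector of length $2|\gamma|A\le2EA$. So the derivative of $|a|^2-|y|^2$ along $D$ is at most $2|D||\psi||\tilde\nabla\psi|+4EA|y|$ in absolute value. Using $p(1+p')\le1$ and $(pp')^2|\psi|^2\le A^2+|y|^2$, we obtain
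\[
0=\int|\tilde\nabla\psi|^2+W\ge\int(\rr-|D|^2-2E)(A^2+|y|^2).
\]
Thus $\psi=0$.

(3) We have $\Dir_{\Gamma(p)}1=p'(\theta'-D)$. So the small eigenvalue is $p'$ times the mean of $\theta'$, up to $O(p'^2)$.
\end{proof}

\subsection{Compatible metrics}

\begin{lemma}\label{path2}
Let $g$ be compatible and $\Ric\ge\mu$ for a constant $\mu>0$. If at each point either $X\le5\mu$ or $\Ric\le18\mu$, then there is a good path.
\end{lemma}

\begin{proof}
Scale so that $\theta'=2$. Then $j=\frac X2n$ and $\Gamma_0=\pi-H$, where $H$ is symmetric and trace free on $\xi$. Its eigenvalues $\pm\lambda$ satisfy $\lambda^2=1-\frac X2<1$. Let $\tau=\tau(p)\ge0$ solve
\[
\tau-\frac{s^2}2\Big(1-\frac1{(1+\tau)^2}\Big)=4\mu pp'.
\]
The left side is strictly increasing in $\tau$, so $\tau$ is continuous and $\tau(1)=0$. The left side is also at least $\tau^2/(1+\tau)$. Take
\[
\Gamma(p)=2p'\Gamma_0+c\,\pi+\tau\pi_n,\qquad c=\frac{s\tau}{1+\tau}.
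\]
We have $*d\pi_n=-*d\pi=2\pi_n-\pi-H$ and
\[
\cof\Gamma(p)=\big((2p'+c)^2-4p'^2\lambda^2\big)\pi_n+\tau\big((2p'+c)\pi+2p'H\big).
\]
So the curvature is \eqref{Fp} plus $-8\mu pp'\pi_n+eH$, where $e=s\tau^2/(1+\tau)\le4\mu spp'$. The term $eH$ contributes $-e\g{Hy,y}$ to $W$. Measuring $W$ and all curvatures in units of $\mu$, we find
\begin{equation}\label{Wk}
W\ge p\Ric[y+a_1n]+p'\Ric[Jy-a_0n]+pp'(4-X)|a|^2+pp'(X-8p)|y|^2 .
\end{equation}
We claim this is positive definite for $p<1$.

If $X\le5$, then $\Ric\ge1$ bounds it below by $p^2a_1^2+p'^2a_0^2+(1+pp'(1-8p))|y|^2$. The last coefficient equals $(p-0.7)^2(8p+2.2)+0.16p-0.078$, which is positive.

Otherwise $x=X-4\in[1,14]$. The coefficients of $a_1^2$ and $a_0^2$ are $p(4+px)$ and $p'(4+p'x)$, so we may assume $|y|=1$. Put $w_p=\g{w,y}$ and $w_{p'}=\g{w,Jy}$. From $\Ric\ge1$ we get $\Ric[y]\ge1+w_p^2/(x+3)$, and likewise for $Jy$. Minimizing over $a$ gives
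\[
W\ge1+pp'(x-4s)-\sum_{r=p,\,p'}\frac{r\,((1-r)x-1)}{(4+rx)(x+3)}\,w_r^2 .
\]
Here $4spp'=s(1-s^2)<\frac25$, and $|w|^2\le(x+3)(14-x)$ by \eqref{w}. Also $r((1-r)x-1)\le pp'(x-1)$ and $(x-1)(14-x)\le7.6\,x$. With $z=pp'x$ we conclude that
\[
W\ge\frac35+z-\frac{7.6\,z}{4+z}=\frac{z^2-3z+2.4}{4+z}>0 .
\]

This proves the claim, and with it (2). At $p=\frac12$ the connection preserves $n$ and $W=\frac S4|\psi|^2-\frac12\g{\Omega,q}$, so positivity of $W$ is \eqref{dom}. Finally $1$ is an eigenvector of $\Dir_{\Gamma(p)}$, with constant eigenvalue $\frac12\tr\Gamma(p)>0$ for $p<1$.
\end{proof}

\subsection{Spectral flow}
Let $\Gamma$ be dominated. Complete $n$ to a global oriented orthonormal frame $\mathfrak f$. Let $\Gamma^\nu$, $\nu\in[0,1]$, be the linear path from the flat connection making $\mathfrak f$ parallel to $\Gamma$. Its curvature is $\nu\,n\otimes\Omega$. Using the $\tilde\nabla$ of $\Gamma^\nu$, define a quadratic form in the 1--jet of $\psi$ by
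\begin{equation}\label{hnu}
h_\nu=|\tilde\nabla\psi|^2-|\Dir_{\Gamma^\nu}\psi|^2+\tfrac S4|\psi|^2-\tfrac\nu2\g{\Omega,q}-\tfrac\nu2\dv(|\psi|^2D).
\end{equation}
Its integral is zero. Completing the square and using \eqref{dom} and $S>0$ shows that
\begin{equation}\label{hpos}
h_\nu\text{ is positive definite on the 1--jets with }\Dir_{\Gamma^\nu}\psi=0 .
\end{equation}
In particular all the operators $\Dir_{\Gamma^\nu}$ are invertible.

\begin{proposition}\label{homotopy}
If there is a good path, then $\xi$ is homotopic as a plane field to the standard positive contact structure.
\end{proposition}

\begin{proof}
By Hamilton's theorem \cite{Ham}, $g$ is joined to a round metric $g_0$ through metrics of positive Ricci curvature. Lemma~\ref{path1} applies to $g_0$ and a positive standard structure compatible with it. Let $\mathfrak f_0$ be a corresponding frame.

Form the following loop of pairs (metric, connection). Go from the flat connection of $\mathfrak f$ to the Levi-Civita connection of $g$, using $\Gamma^\nu$ and the good path. Move to $g_0$ through Levi-Civita connections. Go to the flat connection of $\mathfrak f_0$ using the paths for $g_0$. Finally return to $g$ along Hamilton's path, with trivial twisting connection.

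On the second leg the kernel is exactly the constants, since $b_1=0$. At both ends of that leg the zero eigenvalue moves to the positive side. Everywhere else the operator is invertible; on the last leg this is because $S>0$. So the spectral flow is zero. By the index theorem on the mapping torus \cite{APS}, the spectral flow is, up to sign, the degree of the lift to $\mathrm{SU}(2)$ of the change of frame from $\mathfrak f$ to $\mathfrak f_0$. Hence the frames are homotopic, and so are the plane fields.
\end{proof}

\section{A Dirac operator adapted to the contact structure}\label{S:dirac}

Fix a dominated $\Gamma$, and write $h=h_1$ and $\Dir=\Dir_\Gamma$. Make $\mathbb S$ a Hermitian bundle by $i\psi=\psi n$. Let $\nabla'=\tilde\nabla+\frac12\Gamma\cdot$ be the connection induced by $\nabla^\Gamma$. It is unitary, preserves the splitting $\psi=a+y$, and makes $1$ parallel. We look for a self-adjoint operator that kills $1$ and has a property like \eqref{hpos}.

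Put
\[
T=\tr\Gamma-\Gamma^{t},\qquad v=\Omega\times n,\qquad\Lambda=2\sigma_2(\Gamma)-\tfrac12|D|^2=\tfrac12(\tr T)^2-|T^{\rm sym}|^2 .
\]
By \eqref{dom2},
\begin{equation}\label{Lambda}
\Lambda>\tfrac12|D|^2,\qquad|v|^2<\Lambda\Omega_n+\tfrac14\Lambda^2 .
\end{equation}
Since $\Lambda>0$ and $\g{Tn,n}=\theta'>0$, the eigenvalues of $T^{\rm sym}$ are positive. By Heron's formula their square roots satisfy the strict triangle inequalities.

Let $\mathbf e=\sum e^k\otimes e_k$ be the tautological 1--form and $d'$ the exterior derivative coupled to $\nabla'$. Then
\begin{equation}\label{de}
d'\mathbf e=\sum*e^k\otimes Te_k,\qquad d'd'\mathbf e=\Big(\sum e_k\times F_\Gamma e_k\Big)\vol=v\,\vol .
\end{equation}
For $u=(u_1,u_2,u_3)\in T^*M\otimes\mathbb S$ put
\[
c(u)=\sum e_ku_k,\qquad c_T(u)=\sum(Te_k)u_k,\qquad\QQ(u)=|u|^2-|c(u)|^2,
\]
and define
\[
\DD\psi=c_T(\nabla'\psi)+vy+\tfrac\Lambda2y .
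\]

\begin{lemma}\label{adapted}
The operator $\DD$ is complex linear and self-adjoint, and
\begin{equation}\label{hD}
h+\g{\psi,\DD\psi}=\QQ(\nabla'\psi)+(\Omega_n+\tfrac\Lambda2)|y|^2 .
\end{equation}
Moreover $\QQ$ is positive definite on $\ker c_T$, and $\QQ(u)\ge-|c_T(u)|^2/\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{de} the adjoint of $c_T\nabla'$ is $c_T\nabla'+v$. The adjoint of $\psi\mapsto vy$ is $\psi\mapsto-va$. This gives self-adjointness.

Multiplying out quaternions shows that the bilinear form of $\QQ$ satisfies $\QQ(\Gamma\psi,u)=\g{\psi,c_T(u)-u(D)}$. By \eqref{traces}, $\QQ(\Gamma\psi)=-2\sigma_2(\Gamma)|\psi|^2$. Substituting $\tilde\nabla\psi=u-\frac12\Gamma\psi$ in \eqref{hnu}, with $u=\nabla'\psi$, therefore gives
\[
h=\QQ(u)-\g{\psi,c_T(u)}+\tfrac12\Omega_n|\psi|^2-\tfrac12\g{\Omega,q}.
\]
The last two terms add up to $\Omega_n|y|^2-\g{\psi,vy}$, which proves \eqref{hD}.

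Since $cc^*=3$, the form $\QQ=1-c^*c$ has real index $4$ and inverse $1-\frac12c^*c$. Furthermore
\[
c_T\QQ^{-1}c_T^*=|T|^2-\tfrac12\big((\tr T)^2+|D|^2\big)=-\Lambda .
\]
So the image of $\QQ^{-1}c_T^*$ is a maximal negative subspace, on which $\QQ=-|c_T|^2/\Lambda$. Its $\QQ$-orthogonal complement is $\ker c_T$.
\end{proof}

\begin{lemma}\label{positive}
There are constants $c_0,\eta_0>0$ with the following properties.
\begin{enumerate}
\item If $0\le\eta\le\eta_0$, every 1--jet with $(\DD+\eta)\psi=0$ satisfies
\[
h+(\eta^2/\eta_0-\eta)|\psi|^2\ge c_0(|y|^2+\eta^2|\psi|^2).
\]
\item The form $h$ is positive definite on the 1--jets killed by any convex combination of $\DD+\eta_0$ and $\Dir$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{adapted} the left side in (1) is at least
\[
(\Omega_n+\tfrac\Lambda2)|y|^2+\frac{\eta^2}{\eta_0}|\psi|^2-\frac1\Lambda\big|vy+\tfrac\Lambda2y+\eta\psi\big|^2 .
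\]
For $\eta=0$ this is a positive multiple of $|y|^2$ by \eqref{Lambda}. Cauchy--Schwarz then gives (1) for small $\eta_0$. Together with the positivity of $\QQ$ on $\ker c_T$, this also proves (2) for $\DD+\eta_0$ itself.

For the other combinations put $\hat u_k=\tilde\nabla_k\psi-\frac12\g{D,e_k}\psi-\frac14e_kD\psi$. Completing the square gives $h=\QQ(\hat u)+W'(\psi)$, where
\[
W'(\psi)=W(\psi)-(\tfrac12\dv D+\tfrac18|D|^2)|\psi|^2>\tfrac18|D|^2|\psi|^2\qquad(\psi\ne0)
\]
by \eqref{dom}. Use as coordinates on 1--jets $z=c(\hat u)=\Dir\psi+\frac14D\psi$, the component $\hat u^0$ of $\hat u$ in $\ker c$, and $\psi$. Then
\[
h=\tfrac23(N^2-|z|^2),\qquad N^2=\tfrac32\big(|\hat u^0|^2+W'(\psi)\big),\qquad|\Dir\psi-z|\le N/\sqrt3 .
\]
We can write $(\DD+\eta_0)\psi=\zeta z+\ell(\hat u^0,\psi)$, where $\zeta=-\frac13\sum(Te_k)e_k$. Positivity for this operator says $|\ell|<|\zeta|N$ when $N\ne0$.

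Now $\operatorname{Re}\zeta=\frac13\tr T>0$ and $|\operatorname{Im}\zeta|=\frac13|D|$, while $|D|^2<2\Lambda\le\frac13(\tr T)^2$. Hence $|\zeta+k|\ge|\zeta|+k/\sqrt3$ for all $k\ge0$. So $|z|<N$ on the nonzero jets killed by $\DD+\eta_0+k\Dir$. The case of $\Dir$ itself is \eqref{hpos}.
\end{proof}

\section{Tightness and the Seiberg--Witten equations}\label{S:SW}

\begin{theorem}\label{tight}
Let $\xi$ be a contact structure on $S^3$ homotopic to the standard positive one. If some metric with $\Ric>0$ admits a dominated $\Gamma$, then $\xi$ is tight.
\end{theorem}

We refer to \cite{Nic} for the standard theory of the Seiberg--Witten invariants. Suppose throughout this section, for contradiction, that $\xi$ is overtwisted. Let $\alpha=\g{n,\cdot}$.

\subsection{A closed 4--manifold}
Take four disjoint overtwisted disks. The connected sum of the boundaries of three of them is a Legendrian unknot with $tb=2$, which we choose disjoint from the fourth. Attach a Weinstein handle \cite{Wei} along it, so with framing $+1$. The new boundary is again an overtwisted $S^3$. By Etnyre and Honda \cite{EH}, there is a Stein cobordism from any overtwisted contact 3--manifold to any contact 3--manifold. Attach one that ends at $(S^3,\xi_{\rm std})$, and then attach $\mathbb{CP}^2$ minus a Darboux ball.

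The result is a symplectic cap for $(M,\xi)$. After adding a collar and rescaling, its form $\omega$ is the symplectization of $\alpha$ near the boundary. The cap is simply connected, because the cobordism turned upside down has handles only of index $2$ and $3$. Let
\[
Z=B^4\cup(\text{an interval}\times M)\cup\text{cap}.
\]
It contains two disjoint spheres of square $+1$, so it is a connected sum of two manifolds with $b_+>0$. Thus all its Seiberg--Witten invariants vanish \cite{Wit,Nic}.

The form $\omega$ determines a conjugate pair of spin$^c$ structures outside the ball, and these extend uniquely to $Z$. As $\xi$ is homotopic to $\xi_{\rm std}$, the almost complex structure extends over the ball. So these spin$^c$ structures have expected dimension zero. We will show that the invariant of one of them is $\pm1$.

\subsection{Weitzenb\"ock identities}
Consider a spin$^c$ 4--manifold, with positive spinor bundle $\mathbb S$ and any unitary connection $\nabla$ on $\mathbb S$. In an oriented orthonormal coframe put $\omega_l=\vartheta^0\wedge\vartheta^l+\vartheta^j\wedge\vartheta^k$, for $(j,k,l)$ cyclic. Let $e_l$ be the corresponding quaternion units acting on $\mathbb S$. The symbol of the Dirac operator is $c_4(u)=u_0-\sum e_lu_l$, and the usual quadratic map is $\sigma(\psi)=-\sum\g{e_l\,i\psi,\psi}\omega_l$.

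By a \emph{current} we mean an expression
\[
\beta(\psi)=\g{\Theta\wedge\nabla\psi+Y\psi,\psi},\qquad\Theta=\sum Q\omega_l\otimes e_l .
\]
Here $Y$ is a 3--form with values in $\operatorname{End}_{\mathbb C}\mathbb S$, and $Q$ is a symmetric endomorphism of $\Lambda^+$ whose eigenvalues $q_l$ satisfy the strict triangle inequalities. Such $Q$ form a convex cone. Changing $\nabla$ only changes $Y$.

We have $d\beta=\HH(\nabla\psi,\psi)\vol$ for a Hermitian form $\HH$. For a real 1--form $A$, put $\nabla^A=\nabla+iA$ in place of $\nabla$ in $\beta$. On a closed manifold Stokes' theorem then gives
\begin{equation}\label{stokes}
\int\HH(\nabla^A\psi,\psi)=\int\g{d^+A,Q\sigma(\psi)} .
\end{equation}
For $Q=1$, $Y=0$ and the spin connection, this is the Lichnerowicz formula.

In a frame diagonalizing $Q$,
\[
\HH(u,0)=2\sum q_l\big(\g{u_j,e_lu_k}+\g{u_0,e_lu_l}\big).
\]
On $\ker c_4$ this equals $\sum(q_j+q_k-q_l)|e_ju_j+e_ku_k|^2$, which is positive definite. On the complement $\{u_l=e_lu_0\}$ it is negative definite. So it is nondegenerate, and we can complete the square:
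\[
\HH(u,\psi)=\HH(u-\mathsf K\psi,0)+\mathcal V(\psi).
\]
Thus a current determines a \emph{potential} $\mathcal V$ and an operator $\mathbb D_A\psi=c_4(\nabla^A\psi-\mathsf K\psi)$. For $u=\nabla^A\psi$ they satisfy
\begin{equation}\label{garding}
\HH(u,\psi)\ge c|u-\mathsf K\psi|^2-C|\mathbb D_A\psi|^2+\mathcal V(\psi).
\end{equation}

\subsection{A current on $Z$}
We construct a metric and a current depending on a large number $L$. From now on $c$ and $C$ denote positive constants independent of $L$.

\emph{The neck.} The form \eqref{hnu} satisfies $h_\nu\vol=-d\beta_\nu$, where
\[
\beta_\nu=\g{\mathbf e\wedge\tilde\nabla\psi,\psi}+\tfrac\nu2|\psi|^2*\!D^\flat .
\]
Take functions $\varrho(t)>0$ and $\nu(t)$, and self-adjoint complex linear operators $\DD_t$ on $M$ whose symbols are $c_{T_t}$, with $T_t$ a convex combination of $T$ and $1$. On $\R\times M$ set
\[
\beta=\varrho\,\g{\DD_t\psi,\psi}\vol+\varrho\,dt\wedge\Big(\beta_\nu+\sum\g{(T_te_l)\dot\psi,\psi}*\!e^l\Big).
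\]
Here $\Theta=\varrho(dt\wedge\mathbf e+\sum*e^l\otimes T_te_l)$. The skew part of $T_t$ contributes $\varrho\,b\wedge\mathbf e$ for some 1--form $b$. Diagonalize the symmetric part, with eigenvalues $T_l$, and declare $\vartheta^0=dt+b$ and $\vartheta^l=\sqrt{T_jT_k}\,e^l$ orthonormal. For this smooth metric the $q_l$ are proportional to the $\sqrt{T_l}$. They satisfy the triangle inequalities, because the condition $\sqrt2|T^{\rm sym}|<\tr T$ is convex. So $\beta$ is a current. By self-adjointness, $d\beta$ is $dt\wedge\vol$ times
\begin{equation}\label{neck}
\varrho\big(h_\nu+2\g{\dot\psi,\DD_t\psi}+\g{\dot\DD_t\psi,\psi}\big)+\dot\varrho\,\g{\DD_t\psi,\psi}.
\end{equation}
The potential is the critical value of $\HH$ in the derivatives of $\psi$, and varying $\dot\psi$ forces $\DD_t\psi=0$. Hence, up to the ratio of volume forms, $\mathcal V$ is the value of $\varrho(h_\nu+\g{\dot\DD_t\psi,\psi})$ on a 1--jet killed by $\DD_t$.

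Fix a large $N$. For $-N\le t\le L-1$ take
\[
\varrho=e^{t-L},\qquad\nu=1,\qquad\DD_t=\DD+\eta(t),\qquad\eta(t)=\frac{\eta_0}{1+e^t}.
\]
Since $\dot\eta=\eta^2/\eta_0-\eta$, Lemma~\ref{positive}(1) gives $\mathcal V\ge c\varrho(|y|^2+\eta^2|\psi|^2)$. Going left from $-N$, slowly change $\DD_t$ to $\Dir$ by convex combination. Then slowly lower $\nu$ to $0$, with $\DD_t=\Dir_{\Gamma^\nu}$. By Lemma~\ref{positive}(2) and \eqref{hpos}, $\mathcal V$ stays positive definite. Make $\varrho$ constant near the left end. There $\beta$ is a constant multiple of the Lichnerowicz current of $dt^2+g$.

\emph{The ball.} Run slowly through Hamilton's path from $g$ to a round metric, and attach a smoothed hemisphere. This gives a metric of positive scalar curvature on $B^4$. Extend $\beta$ by the same multiple of its Lichnerowicz current, whose potential is positive, and extend $\varrho$ by a constant. Everything to the left of $t=0$ is independent of $L$, apart from the factor $e^{-L}$.

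\emph{The cap.} For $t\ge0$ use $\nabla=\nabla'$. Cut $\eta$ off to zero on $[L-1,L]$. Near $t=L$, \eqref{de} shows that the diagonal part of $\Theta$ is $\omega\otimes n$ with $\omega=d(e^{t-L}\alpha)$, and that
\begin{equation}\label{cap}
\beta=\g{\Theta\wedge\nabla\psi+(d'\Theta)y+Y'y,\psi},
\end{equation}
where $Y'=\frac12\varrho\Lambda\,\vol$.

Extend the metric over the cap so that $\omega$ is self-dual. The bundle $\mathbb S$ extends as the sum of the two eigenlines of $\omega$, the first being trivialized by $1$. Extend $\nabla$ as a split connection with $\nabla1=0$. By convexity, extend $Q$ so that $Q\sigma(1)=\omega$. Cut off $Y'$, define $\beta$ by \eqref{cap}, and extend $\varrho$ to a fixed positive function. If $F$ is the curvature of $\nabla$, then
\[
d\beta=-\g{(\Theta\wedge\nabla\psi+(d'\Theta)y)\wedge\nabla\psi}+\g{d'\Theta\wedge\nabla a+F\wedge\Theta y,\psi}+d\g{Y'y,y}.
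\]
As $d\omega=0$, the form $d'\Theta$ is off-diagonal, and $F$ takes values in the second eigenline. So $\HH$ does not involve the undifferentiated $a$, and neither do $\mathsf K$ and $\mathcal V$.

\emph{Summary.} Let $U$ be the union of the cap and $[L-1,L]\times M$. By \eqref{hD} and \eqref{neck}, $|\mathsf K\psi|\le C(|y|+\eta|\psi|)$ for $0\le t\le L-1$. Together with \eqref{garding}, our bounds give, on all of $Z$,
\begin{equation}\label{point}
\HH(\nabla^A\psi,\psi)\ge c\varrho|\nabla^A\psi|^2-C\varrho|\mathbb D_A\psi|^2-C\,1_U\big(|y|^2+e^{-L}|\psi|^2\big).
\end{equation}
Let $\psi_0=\chi\cdot1$, where $\chi(t)$ rises from $0$ to $1$ on $[0,1]$. Then:
\begin{itemize}
\item $|\mathbb D_0\psi_0|\le Ce^{-L}/\varrho$;
\item the $\HH$-pairing with the 1--jet of $\psi_0$ has norm at most $Ce^{-L}$;
\item $Q\sigma(\psi_0)=\chi^2\omega$ differs from a closed form by $O(e^{-L})$, supported in $[0,1]\times M$;
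\item $c\varrho\le Q\le C\varrho$.
\end{itemize}

\subsection{Counting solutions}
Fix a large constant $r$, independent of $L$, and consider
\begin{equation}\label{SW}
\mathbb D_A\psi=0,\qquad d^+A=r\varrho\,\big(\sigma(\psi_0)-\sigma(\psi)\big).
\end{equation}
After rescaling $\psi$, these are the Seiberg--Witten equations, perturbed by a self-dual 2--form and by a complex linear zeroth order term in the Dirac operator. That term changes the Weitzenb\"ock formula for $\Delta|\psi|^2$ by $O(|\psi|^2+|\psi||\nabla^A\psi|)$. So the usual $C^0$ bound and compactness hold while it is scaled to zero, and \eqref{SW} computes the usual invariant.

Write $\|\cdot\|$ for the $L^2$ norm, and put
\[
\|\phi\|_\varrho=\|\varrho^{1/2}\phi\|,\qquad\|(A,\phi)\|=\|A\|_{L^2_1}+\|\nabla\phi\|_\varrho+\|\phi\|_\varrho .
\]

\begin{lemma}\label{uniform}
If $d^*A=0$, then $\|A\|_{L^4}+\|A\|_{L^2_1}\le C\|d^+A\|$. For any unitary connection,
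\[
\|\varrho^{1/2}\phi\|_{L^4}+\|\phi\|_\varrho\le C\big(\|\nabla\phi\|_\varrho+\|\phi\|_{L^2(U)}\big).
\]
\end{lemma}

\begin{proof}
The metrics have uniformly bounded geometry, so the $L^4$ bounds follow from the others. Cover $Z$ by its two ends and a chain of isometric slabs, with overlaps $I\times S^3$. On each piece $dA$ has a primitive whose $L^2$ norm is controlled by that of $dA$. On overlaps these differ by differentials of controlled functions. Patching gives $A'$ with $dA'=dA$ and $\|A'\|\le C\|dA\|$. Since $b_1(Z)=0$ and $d^*A=0$, we have $\|A\|\le\|A'\|$. Now use Bochner's formula and $\|dA\|^2=2\|d^+A\|^2$.

For the second estimate, Kato's inequality reduces us to the function $f=|\phi|$. On the neck use $\int_0^{t_1}e^tf^2\le2e^{t_1}f(t_1)^2+4\int_0^{t_1}e^t\dot f^2$, averaged over $t_1\in[L-1,L]$. On the fixed piece $\{t\le1\}$ use the Poincar\'e inequality.
\end{proof}

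We fix the gauge by writing $\psi=\psi_0+\phi$ and requiring
\begin{equation}\label{slice}
d^*A=0,\qquad\int_U\g{\phi,i\psi_0}=0 .
\end{equation}

\begin{lemma}\label{near}
Every solution of \eqref{SW} is gauge equivalent to one that satisfies \eqref{slice} and has $\|(A,\phi)\|=o(1)$, uniformly as $L\to\infty$.
\end{lemma}

\begin{proof}
Put $\Sigma=\sigma(\psi)-\sigma(\psi_0)$. By \eqref{stokes},
\[
\int\HH+r\int\varrho\g{\Sigma,Q\Sigma}=\int dA\wedge\chi^2\omega\le Ce^{-L}\|d^+A\| .
\]
On $U$, $|\Sigma|^2$ is a constant multiple of $(|\psi|^2-1)^2+4|y|^2$. So for $r$ large the second term absorbs the negative terms of \eqref{point}, up to $O(e^{-L})$. This gives
\[
\|\nabla^A\psi\|_\varrho^2+\|\varrho\Sigma\|^2+\|d^+A\|^2\le Ce^{-L}.
\]
Take $d^*A=0$. By Lemma~\ref{uniform}, $\|A\|_{L^2_1}\to0$ while $\|\varrho^{1/2}\psi\|_{L^4}$ stays bounded. Hence $\|\nabla\psi\|_\varrho\to0$. On $U$ we have $y\to0$ and $|\psi|\to1$ in $L^2$, so $a$ is close to a unit constant. A constant gauge transformation then achieves \eqref{slice} with $\|\phi\|_{L^2(U)}\to0$. Apply Lemma~\ref{uniform} once more.
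\end{proof}

Let $\Sigma'$ be the derivative of $\sigma$ at $\psi_0$ in the direction $\phi$. The linearization of \eqref{SW} at $(0,\psi_0)$ is
\[
\mathcal L(A,\phi)=(\zeta_1,\zeta_2)=\big(\mathbb D_0\phi+c_4(iA\psi_0),\ d^+A+r\varrho\Sigma'\big).
\]

\begin{lemma}\label{linear}
For $L$ large, $\mathcal L$ is invertible on the space \eqref{slice}, and $\|(A,\phi)\|\le C(\|\zeta_1\|_\varrho+\|\zeta_2\|)$.
\end{lemma}

\begin{proof}
Put $u=\nabla\phi+iA\psi_0$. Apply \eqref{stokes} to $(\epsilon A,\psi_0+\epsilon\phi)$ and take the coefficient of $\epsilon^2$. The term pairing the jet of $\psi_0$ with $iA\phi$ is $O(e^{-L/2})\|(A,\phi)\|^2$, because $\varrho\ge ce^{-L}$. Therefore
\[
\int\HH(u,\phi)=\int\g{\zeta_2-r\varrho\Sigma',Q\Sigma'}+O(e^{-L/2})\|(A,\phi)\|^2 .
\]
On $U$, $\Sigma'$ controls all components of $\phi$ except $\g{\phi,i\psi_0}$. So for $r$ large, \eqref{point} applied to the jet $(u,\phi)$ gives
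\[
\|u\|_\varrho+\|\varrho\Sigma'\|\le C\big(\|\zeta_1\|_\varrho+\|\zeta_2\|+e^{-L/4}\|(A,\phi)\|\big).
\]
The same bound follows in turn for $\|d^+A\|$, for $\|A\|_{L^2_1}$ and for $\|\nabla\phi\|_\varrho$. It then follows for $\|\phi\|_{L^2(U)}$ by \eqref{slice} and the Poincar\'e inequality, and for $\|\phi\|_\varrho$ by Lemma~\ref{uniform}. This proves the estimate. The index of $\mathcal L$ on \eqref{slice} is the expected dimension, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}]
On the space \eqref{slice}, the equations \eqref{SW} read
\[
(\mathbb D_0\psi_0,0)+\mathcal L(A,\phi)+\big(c_4(iA\phi),\,r\varrho\,\sigma(\phi)\big)=0 .
\]
In the norms of Lemma~\ref{linear}, the first term is $O(e^{-L/2})$. The last is a quadratic map, bounded uniformly in $L$ by Lemma~\ref{uniform}. So for large $L$ the contraction principle gives exactly one solution in a small ball of fixed radius. This solution is irreducible and nondegenerate, and it is smooth by elliptic regularity. By Lemma~\ref{near} there are no others. The Seiberg--Witten invariant of $Z$ is therefore $\pm1$, a contradiction.
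\end{proof}

\section{The contact sphere theorem}\label{S:CST}

\subsection{Proofs}

\begin{proof}[Proof of Theorems~\ref{main}, \ref{general} and \ref{ricci}]
By Lemma~\ref{alg}, the hypothesis of Theorem~\ref{main} implies \eqref{hyp}, which implies $\Ric>0$. So in all cases the universal cover is $S^3$, by the theorems of Myers and Hamilton \cite{Ham}. We pass to it.

Under \eqref{hyp}, Lemma~\ref{path1} provides a good path. Under the hypotheses of Theorem~\ref{ricci}, Lemma~\ref{path2} does; in the first case we use that $X=\theta'^2-|\nabla n|^2\le\theta'^2/2$. Proposition~\ref{homotopy} and Theorem~\ref{tight} now show that $\xi$ is tight. By Eliashberg \cite{Eli}, every tight contact structure on $S^3$ is standard.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Here $D=0$, and $\rr>0$ by Lemma~\ref{alg}. Equation~\eqref{div} holds for any plane field and gives $\theta'^2\ge X>0$. So $n^\perp$ is contact, and Theorem~\ref{general} applies.
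\end{proof}

\subsection{Possible extensions}
Two questions are left open. The correction in Theorem~\ref{main} cannot be omitted \cite{PS}, but we do not know its optimal coefficients, or whether the divergence term is needed. Secondly, for compatible metrics the only obstacle to assuming just $\Ric>0$ is the last term of \eqref{Wp}. Lemma~\ref{path2} offsets this term by a constant, and that is where the numbers in Theorem~\ref{ricci} come from. We do not expect them to be optimal.

\section{Examples}\label{S:ex}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Take functions $\varphi(z)>0$ and $\lambda(z)\in[0,1)$ on an interval $I$, and put $f=\varphi'/\varphi$. Let $\alpha(z),\gamma(z)$ be a basis of translation invariant 1--forms on $\R^2$ solving
\[
\alpha'=2\gamma,\qquad\gamma'=-2\lambda\alpha+f\gamma .
\]
On $\R^2\times I$ the metric $\alpha^2+\gamma^2+dz^2$ is compatible with $\ker\alpha$, with $\theta'=2$. In the dual frame $n,e,\partial_z$, the structure equations give the following nonzero components of the Ricci tensor:
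\begin{align*}
X&=2(1-\lambda^2),&\Ric(n,e)&=\lambda'+2f\lambda,\\
\Ric[e]&=-\varphi''/\varphi-2(1-\lambda^2),&\Ric[\partial_z]&=-\varphi''/\varphi-2(1-\lambda)^2 .
\end{align*}
Thus $m=\Ric[e]$, and it suffices to arrange
\begin{equation}\label{ex}
(\lambda'+2f\lambda)^2<2C(1-\lambda^2)\big(-\varphi''/\varphi-2(1-\lambda^2)\big).
\end{equation}

Choose $\kappa\in(2/\sqrt C,2)$ and $c\in(2/\kappa^2,C/2)$. Start with a constant $\lambda$ close to $1$, and with $\varphi=\sin^k(\kappa z)$ on $(0,\pi/\kappa)$, where $k=c(1-\lambda^2)$. Then $-\varphi''/\varphi=k\kappa^2+(1/k-1)f^2$, so \eqref{ex} holds.

For a constant vector $V\in\R^2$, the function $b=\alpha(V)$ solves
\[
(b'/\varphi)'+4\lambda b/\varphi=0 .
\]
The function $\sin^{k+1}(\kappa z)$ solves this equation with $4\lambda$ replaced by $(k+1)\kappa^2$, which is smaller for $\lambda$ near $1$. So a compactly supported truncation of it makes $\int(b'^2-4\lambda b^2)/\varphi$ negative. Hence every solution $b$ vanishes somewhere in a fixed compact interval $I_0$.

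We now close up the two ends, working outside $I_0$. Near an end $|f|$ is large and $\int|f|$ diverges. So we can lower $\lambda$ to $0$ with $|\lambda'/f|$ as small as we like, and this preserves \eqref{ex}. Where $\lambda=0$, \eqref{ex} says only that $-\varphi''/\varphi>2$. We keep this inequality while making $-\varphi''/\varphi$ equal to a constant $\kappa_1^2$, and we stop when $\varphi$ vanishes.

Place this end at $z=0$. Then $\gamma=\sin(\kappa_1z)\gamma_0$ and $\alpha=\alpha_0+\frac2{\kappa_1}(1-\cos\kappa_1z)\gamma_0$. Let $V_0$ satisfy $\alpha_0(V_0)=0$ and $\gamma_0(V_0)=2\pi/\kappa_1$. After dividing by $V_0$, the form and the metric extend smoothly over the axis $z=0$.

The other end gives a vector $V_1$. It is parallel to $V_0$ only if $\alpha(V_0)$ vanishes at both ends. By Sturm comparison we can avoid this by slightly increasing $\lambda$ on a small interval outside $I_0$. The quotient by $\mathbb ZV_0+\mathbb ZV_1$ then closes up to $S^3$. At a zero of $\alpha(V_0)$ in $I_0$, the meridians of the torus are Legendrian unknots with $tb=0$. So the contact structure is overtwisted.
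\end{proof}

\end{document}
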